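\documentclass[12pt]{article}

\usepackage{amsmath,amssymb}

\newcommand{\ket}[1]{|#1\rangle}
\newcommand{\bra}[1]{\langle #1|}
\newcommand{\one}{{\bf 1}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\done}{\hfill$\Box$\medskip}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}

\begin{document}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{center}
{\bf {\large {Arbitrary Post-measurement Nonlocal Gates\\[2mm] with Doubly Logarithmic Entanglement}}}\\[8mm]

{\bf Abstract}
\vspace{2mm}

\begin{minipage}{13cm}
A nonlocal gate whose measurements are all left to the end must replace interaction by entanglement.
We show that any fixed gate between two sites can be performed in this way, with error $\epsilon$, using
$O(\log\log(1/\epsilon))$ ebits, and that this order is optimal for almost every gate. The best earlier
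bound was $O(\log(1/\epsilon))$, even for two qubits. We also show that every gate with algebraic
entries can be performed exactly with finitely many ebits, on any number of sites. This is the converse of a
recent impossibility theorem and completes the classification of exact gates.
\end{minipage}
\end{center}
\vspace{.5cm}

Gates on distant qubits can be built from shared ebits, local operations and classical messages
\cite{eisert,gottesman}. Usually one site has to wait for a measurement result from another before it can go on.
Song \cite{song} removed this waiting for several CNOT networks on two and three qubits, and asked whether
single-qubit operations, and eventually a whole computation, could be included. The same task is now known as
instantaneous nonlocal computation. Every gate can be approximated in this way \cite{vaidman,buhrman}, and
Beigi and K\"onig \cite{beigi} reach error $\epsilon$ with a number of ebits polynomial in $1/\epsilon$.
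For two qubits, Gonzales and Chitambar \cite{gonzales} lowered this to $O(\log(1/\epsilon))$.
Exact schemes are known for gates built on finite groups \cite{yu} and for Clifford+$T$ circuits \cite{speelman}.
On the other hand, Folkertsma {\it et al.} \cite{folkertsma} recently proved that only countably many gates, up to
local unitaries, have an exact scheme with finite resources, and that ${\rm diag}(1,1,1,\lambda)$ has none if $\lambda$
is transcendental. It is therefore natural to ask which gates are exact, and how fast the cost of the
others grows as $\epsilon\to0$.

As in \cite{song}, we count ebits and regard classical information as free. Let $U$ act on $n$ qubits divided among
several sites. In a {\it post-measurement network}, each site applies a unitary to its inputs, its halves of the
ebits and its ancillas, and then measures some of these qubits. The results are announced, and each site applies a local
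correction and keeps only its output qubits. In describing a network we may let a site use its {\it own} results
early, since such a measurement can be replaced by controlled gates and moved to the end. The error is half the
diamond distance from $U$, and $E(U,\epsilon)$ is the least number of ebits that must be shared for the error to be at most $\epsilon$.
We call $U$ and $LUL'$ locally equivalent when $L$ and $L'$ are products of single-site unitaries, and we call a
gate algebraic when all its entries are algebraic numbers. Logarithms are to base 2.

\begin{theorem}\label{approx}
For every $n$-qubit gate between two sites and every $0<\epsilon\le1/4$,
\begin{equation}
E(U,\epsilon)\le C_n\log\log(1/\epsilon),
\end{equation}
where $C_n$ depends only on $n$. For two qubits, $E(U,\epsilon)\le3\log\log(1/\epsilon)+O(1)$.
Conversely, there is a constant $c>0$ such that, for Haar-almost every $U$, we have
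$E(U,\epsilon)\ge c\log\log(1/\epsilon)$ for all sufficiently small $\epsilon$. The same lower bound holds for
$e^{i\theta\sigma_z\otimes\sigma_z}$ with almost every $\theta$.
\end{theorem}

\begin{theorem}\label{exact}
On any number of sites, $E(U,0)$ is finite if and only if $U$ is locally equivalent to an algebraic gate.
If $U$ itself is algebraic, the corrections can be taken to be Pauli gates.
\end{theorem}

The ``only if'' half of Theorem \ref{exact} is in substance the result of \cite{folkertsma}. We derive it near the
end, because the same calculation with an error term leads to our lower bound. To our knowledge the
``if'' half and both bounds of Theorem \ref{approx} are new.

We first review how two sites $A$ and $B$ can follow a circuit without exchanging results, using ideas of
Vaidman \cite{vaidman} and Speelman \cite{speelman}. Site $B$ teleports its inputs to $A$ and keeps the results.
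From then on $A$ holds $P\ket\psi$, where $\ket\psi$ is the intended state and $P$ is a product of Pauli
gates. It is determined by the results of $B$ together with the string of results of $A$, which we call the {\it record}.
A Clifford gate at $A$, or a further teleportation from $B$, changes $P$ in a known way and adds nothing to the record.

Now suppose the next gate is a rotation $R(\theta)=e^{i\theta\sigma_z}$ of one qubit. Put $k=0$ or $1$ according as $P$
commutes or anticommutes with this $\sigma_z$. Since
\begin{equation}
R((-1)^k\theta)\,P=P\,R(\theta),
\end{equation}
the basis state $\ket x$ of the physical qubit should receive the phase
\begin{equation}
e^{i\theta z},\qquad z=(-1)^{x+k}. \label{goal}
\end{equation}
Site $B$ could compute $k$ if it knew the record. We therefore provide a separate batch of ebits for each possible
value of the record. Site $B$ treats every batch as though its label were the true record, while $A$ touches only
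the correct batch. The other batches have no effect on the data. At this price we may assume that $B$ knows $k$.

For $\theta=\pi/8$, which is a $T$ gate up to Clifford gates, a batch is a single ebit. Site $B$ applies $R(-k\pi/4)$
to its half and measures $\sigma_x$, obtaining $(-1)^s$. Site $A$ applies $R(\pi/8)$ to the data qubit, performs a CNOT from it
onto the other half, and measures that half, obtaining $r$. The bits $r,s$ are uniformly random. Up to a phase, the
data undergo $\sigma_z^{s+kr}R((-1)^k\pi/8)$, and the first factor is absorbed into $P$. Thus each $T$ gate is
exact and lengthens the record by one bit.

For other angles we introduce a {\it source}. It consists of $\mu$ ebits $\ket\Phi$, isometries $V_0,V_1$ on the
halves at $A$, isometries $W_0,W_1$ on the halves at $B$, and a Clifford+$T$ circuit $\Gamma$. The output at each site is divided
into an {\it active} and an {\it idle} register. The circuit acts only on two control qubits and the active registers, which include
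any ancillas it needs. We have a source for $\theta$ with error $\delta$ if, for all bits $x,k$,
\begin{equation}
\Gamma\,\ket{x,k}\,(V_x\otimes W_k)\ket\Phi=\ket{x,k}\ket{\xi_{xk}},\qquad
\big\|\ket{\xi_{xk}}-e^{i\theta z}\ket{\eta_k}\big\|\le\delta, \label{source}
\end{equation}
where the unit vectors $\ket{\eta_k}$ do not depend on $x$. To obtain $\Gamma$ we will use the theorem of Giles and
Selinger \cite{giles}: a unitary on qubits with entries in $\Z[1/\sqrt2,i]$ has an exact Clifford+$T$ circuit with one ancilla.

\begin{lemma}\label{compose}
Let a two-site gate $U$ be a product of Clifford gates and $g$ rotations. Suppose each angle has a source with at most
$\mu$ ebits and error $\delta$, whose circuit has at most $\tau$ qubits and at most $\tau$ $T$ gates. Then $U$ has a network with
Pauli corrections, error at most $g\delta$, and at most $2n+g\,2^{g\tau}(\mu+2\tau)$ ebits.
\end{lemma}

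{\it Proof.} At each rotation, $A$ applies $V_x$ controlled by the data qubit. Site $B$ applies $W_k$ and teleports
$\ket k$ and its active register to $A$. They carry out $\Gamma$ as above and set the extra registers aside. After the last gate, $A$ teleports the
outputs of $B$ back, and $P$ is corrected once the results are announced. Until then the record has at most $g\tau$ bits, so
no step needs more than $2^{g\tau}$ batches. This gives the count.

The distribution of the results is independent of the input. For fixed results, each rotation step is, apart from known Pauli gates, an isometry
within $\delta$ in operator norm of $R((-1)^k\theta)\otimes\ket k\ket{\eta_k}$. Hence the corrected final state
is within $g\delta$ of $U\ket\psi$ times a state of the discarded registers, even if the input is
entangled with a reference system. Averaging over the results proves the error bound. \done

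Let us see with one ebit how a source might be made. Start from $\sum_e\ket{e,e}$ and call one site the {\it owner}.
The owner labels each term by the sign $\pm=(-1)^{e+o}$, where $o$ is its own bit, $x$ or $k$. The other site, whose
bit is $o'$, applies the phase $\exp[i\gamma(-1)^{e+o'}]$. This phase equals $e^{\pm i\gamma z}$, so half of the state
is rotated the wrong way. The familiar remedy is to measure the sign and, on failure, try again with twice the angle
\cite{cirac,groisman,gonzales}. Each halving of the error then costs new ebits.

We will instead keep the branches coherent and average their angles. Suppose $\ell$ branches of equal amplitude,
numbered by $l$ modulo $\ell$, carry phases $e^{i\gamma_lz}$ with $\sum_l\gamma_l=\ell\theta$. We can then
choose numbers $p_l$ with $p_{l+1}=p_l+\gamma_l+\gamma_{l+1}-2\theta$ all the way round the cycle. Give branch $l$ the fixed extra
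phase $e^{ip_l}$, and shift $\ket{l+1}\to\ket l$ if $z=-1$. For both values of $z$ the result is
\begin{equation}
\sum_l e^{i(p_l+\gamma_lz)}\ket l\ \longrightarrow\ e^{i\theta z}\sum_l e^{i(p_l+\gamma_l-\theta)}\ket l .
\label{average}
\end{equation}
The only joint operation is the shift, and it does not depend on the angles. This allows the successive
attempts to lie in different terms of one entangled state, rather than in different ebits.

\begin{lemma}\label{small}
For every $\theta$ and every $N=2^m\ge2$ there is a source with $m+2$ ebits and error $2^{-N/2}$. Its circuit $\Gamma$ is
the same for all $\theta$ and $N$.
\end{lemma}

{\it Proof.} Write the ebits as
\begin{equation}
\ket\Phi=\frac1{\sqrt{4N}}\sum_{t=0}^{N-1}\ \sum_{s\in\{G,C\}}\ \sum_{e=0}^1\ket{t,s,e}_A\ket{t,s,e}_B .
\end{equation}
Thus each {\it column} $t$ contains two {\it links} $G_t$ and $C_t$, and each link will be used like the ebit in the example.
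Site $A$ owns the odd columns and $B$ the even ones. The angles are
\begin{equation}
\gamma(G_t)=(2^{t+2}N-1)\theta,\qquad \gamma(C_t)=(4t+3-4N)\theta,
\end{equation}
and the two branches $s_t^\pm$ of a link have angles $\pm\gamma(s_t)$.

We distribute the branches among the {\it cells} of Table \ref{cells}. A cell is a cyclic list of {\it slots} of equal weight,
each filled by a branch. It lies in a {\it gap} $j$, meaning that it uses only the columns $j-1$ and $j$. The last
column of the table follows from
\begin{equation}
\gamma(C_j)-\gamma(C_{j-1})=4\theta,\qquad \gamma(G_j)-2\gamma(G_{j-1})=\theta
\end{equation}
and the values at the two ends. So every cell except the last has mean angle $\theta$. Also, the slots filled by any one branch have total weight 1.
For $G_t^-$ with $t\le N-2$ this total is $(1-2^{-t})+2\cdot2^{-t-1}$, and the other cases can be read off directly.
For a slot $q$, let $w_q$ be its weight, $\gamma_q$ its angle, and $p_q$ the phase required in (\ref{average}) for its cell.
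In the last cell put $p_q=0$.

\begin{table}
\begin{center}
\renewcommand{\arraystretch}{1.3}
\begin{tabular}{|l||l|l|l|}\hline
Gap & Slots & Weight & Sum of angles\\ \hline\hline
$j=0$ & $G_0^+,\ C_0^+$ & $1$ & $2\theta$\\
$0<j<N$ & $G_j^+,\ G_j^-,\ C_j^+,\ C_{j-1}^-$ & $1-2^{-j}$ & $4\theta$\\
$0<j<N$ & $G_j^+,\ G_{j-1}^-,\ G_{j-1}^-,\ C_j^+,\ C_{j-1}^-$ & $2^{-j}$ & $5\theta$\\
$j=N$ & $C_{N-1}^-$ & $1$ & $\theta$\\
$j=N$ & $G_{N-1}^-$ & $2^{1-N}$ & $\theta-2^{N+1}N\theta$\\ \hline
\end{tabular}
\end{center}
\caption{The cells used in Lemma \ref{small}. The weight shown is that of each slot. Only the last cell, which has exponentially
small weight, can have the wrong mean angle.}\label{cells}
\end{table}

We must now arrange that the shifts involve only a fixed number of qubits. Let the {\it name} of a slot consist of its
row in the table, its position in that row, and the parity of its gap. There are 22 names. Each active register has
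five qubits, enough to hold either a name or one of the four pairs $(s,e)$. Each idle register holds an integer between $-1$ and $N$.
For a slot $q$ in gap $j$, let $j_A(q)$ be the even member and $j_B(q)$ the odd member of $\{j-1,j\}$. With the idle register written first, define
\begin{equation}
V_x\ket{t,s,e}=
\begin{cases}
\exp[i\gamma(s_t)(-1)^{e+x}]\ \ket t\ket{s,e}, & t\ \text{even},\\[1mm]
\sum_q\sqrt{w_q}\,e^{ip_q}\ \ket{j_A(q)}\ket{{\rm name}(q)}, & t\ \text{odd},
\end{cases}
\end{equation}
where the sum runs over the slots filled by $s_t^\pm$ with $\pm=(-1)^{e+x}$. Define $W_k$ in the same way, with $k$ for $x$, $j_B$ for $j_A$, and
even and odd exchanged. A slot is determined by its name together with either $j_A$ or $j_B$, and different branches fill
different slots. Since the weights of a branch add up to 1, these maps are isometries.

Consider the term of $(V_x\otimes W_k)\ket\Phi$ belonging to a slot $q$ filled from column $t$. If $A$ is the owner, then $t$ is odd, so the
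idle register of $B$ holds $t=j_B(q)$. If $B$ is the owner, that of $A$ holds $t=j_A(q)$. Hence
\begin{equation}
(V_x\otimes W_k)\ket\Phi=\sum_q\sqrt{\frac{w_q}{4N}}\ e^{i(p_q+\gamma_qz)}\,
\ket{j_A(q),j_B(q)}_{\rm idle}\,\ket{c(q,x,k)}_{\rm active},
\end{equation}
and the idle state is the same for all slots of a cell. The string $c(q,x,k)$ consists of ${\rm name}(q)$ at the owner and $(s,e)$ at the other site.
The name fixes the owner, $s$ and the sign, and the sign and the owner's bit fix $e$. So for given $x,k$, the string $c$ is a
one-to-one function of the name, and this function involves neither $\theta$ nor $N$. There is therefore a fixed permutation
$\Gamma$ of the twelve-bit strings such that
\begin{equation}
\Gamma\ket{x,k}\ket{c(q,x,k)}=\ket{x,k}\ket{{\rm name}(q'),0},
\end{equation}
where $q'=q$ if $z=1$, and $q'$ is the slot preceding $q$ in its cell if $z=-1$. By \cite{giles} it has a Clifford+$T$ circuit. Put
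\begin{equation}
\ket{\eta_0}=\ket{\eta_1}=\sum_q\sqrt{\frac{w_q}{4N}}\ e^{i(p_q+\gamma_q-\theta)}\ket{j_A(q),j_B(q)}\ket{{\rm name}(q),0}.
\end{equation}
By (\ref{average}), $\ket{\xi_{xk}}$ and $e^{i\theta z}\ket{\eta_k}$ agree in every cell but the last. Their distance is at most
$2\sqrt{2^{1-N}/(4N)}\le2^{-N/2}$. \done

The upper bounds of Theorem \ref{approx} now follow. Up to a phase, any $U$ is a product of CNOT gates, Hadamard gates and $g$
rotations, with $g$ depending only on $n$ \cite{barenco}. We use Lemmas \ref{compose} and \ref{small} with
$m=\lceil\log\log(g/\epsilon)\rceil+1$. The number of batches stays fixed as $\epsilon\to0$, because $\Gamma$ does.

A two-qubit gate is locally equivalent to
$\exp[i(\theta_1\sigma_x\otimes\sigma_x+\theta_2\sigma_y\otimes\sigma_y+\theta_3\sigma_z\otimes\sigma_z)]$ \cite{kraus}.
A CNOT and a Hadamard gate turn the three generators into $\sigma_z\otimes\one$, $-\sigma_z\otimes\sigma_z$ and $\one\otimes\sigma_z$.
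If the parity is computed into an ancilla, and later uncomputed, we have rotations of three different qubits. All three pairs
$V_x,W_k$ can then be applied while the record is still empty, and the three circuits $\Gamma$ afterwards. The cost is $3(m+2)+O(1)$ ebits, as claimed.
For $e^{i\theta\sigma_z\otimes\sigma_z}$ a single source suffices, giving $\log\log(1/\epsilon)+O(1)$. Moreover, the last cell is also
correct when $2^{N+1}N\theta$ is a multiple of $\pi$. The angle $\theta=\pi/2^h$ is therefore exact with $\log h+O(1)$ ebits,
whereas angle doubling and the group method of \cite{yu} use a number linear in $h$.

Next we consider exact gates in general. A phase $\lambda$ can be produced by preparing an eigenvector of a Clifford+$T$ circuit, as in the
catalytic embeddings of Amy {\it et al.} \cite{amy}. However, all algebraic conjugates of such a $\lambda$ have modulus one,
so this method cannot reach every algebraic phase. We will keep a Clifford+$T$ circuit at the end, but let both sites act on the shared state first.

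Let $\lambda$ be algebraic with $|\lambda|=1$, and let $F=\Q(\lambda)\subset\mathbb C$. For finite lists $u,u'$ of elements of $F$, write $u\sim u'$ if,
after zeros are appended, an orthogonal matrix with entries in $\Z[1/2]$ takes $u$ to $u'$. This is an equivalence relation
that respects concatenation, which we denote by $\oplus$. Define
\begin{equation}
Q(u)=\sum_l u_l\otimes u_l\ \in\ F\otimes_\Q F .
\end{equation}

\begin{lemma}\label{lists}
If the entries of $u$ and of $u'$ generate the same additive group $\mathcal L$, and $Q(u)=Q(u')$, then
$u^{\oplus h}\sim u'^{\oplus h}$ for some $h\ge1$.
\end{lemma}

{\it Proof.} The classes $[u]$ of lists in $\mathcal L$ form a commutative monoid under concatenation, which we write as addition. We have $[0]=0$ and $[-a]=[a]$.
The tensor product of two Hadamard matrices takes $(a,a,b,b)$ to $(a+b,0,a-b,0)$, so
\begin{equation}
[a+b]+[a-b]=2[a]+2[b]. \label{para}
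\end{equation}
Form the group of formal differences of classes and tensor it with $\Q$. There (\ref{para}) is the parallelogram law, so
$([a+b]-[a-b])/4$ is additive in each of $a,b$ and equals $[a]$ when $a=b$. It extends to a $\Q$-bilinear map on $F$.
Therefore $Q(u)=Q(u')$ implies that $[u]$ and $[u']$ have the same image. In the monoid this means that
$\alpha+\omega=\beta+\omega$ for some class $\omega$, where $\alpha=r[u]$ and $\beta=r[u']$ for some $r\ge1$.

It remains to remove $\omega$. By (\ref{para}), the elements $a$ for which $[a]$ is a summand of a multiple of $\alpha$ form a group.
This group contains the entries of $u$, so it is $\mathcal L$. The same holds for $\beta$. Thus, for some $K\ge1$, $\omega$ is a summand of both $K\alpha$ and
$K\beta$. An $\alpha$ may then be changed into a $\beta$ in any sum that also contains $K\alpha$ or $K\beta$.
In a sum of $2K$ terms, each $\alpha$ or $\beta$, the other $2K-1$ terms always include $K$ of one kind. Changing the terms one at a time
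gives $2K\alpha=2K\beta$. \done

\begin{lemma}\label{algebraic}
If $e^{i\theta}$ is algebraic, there is a source for $\theta$ with two ebits and no error.
\end{lemma}

{\it Proof.} Take $\lambda=e^{4i\theta}$. We will find eight nonzero lists $u_j^x$, with $j=0,1,2,3$ and $x=0,1$, all of the same Euclidean norm, such that
\begin{equation}
\bigoplus_j u_j^1\sim\bigoplus_j u_j^0,\qquad
\bigoplus_j\lambda^{j-1}u_j^1\sim\bigoplus_j\lambda^ju_j^0 . \label{wanted}
\end{equation}
Given these lists, pad them with zeros and normalize them to states $\ket{u_j^x}$ of a large enough register of qubits. With $\ket\Phi=\frac12\sum_j\ket{j,j}$, put
\begin{equation}
V_x\ket j=e^{-2i\theta x}\ket j\ket{u_j^x},\qquad W_k\ket j=e^{i\theta(1-2k)}\lambda^{kj}\ket j ,
\end{equation}
with all registers active. The circuit $\Gamma$ erases the second copy of $j$ by two CNOT gates. Then, if $x=1$, it applies the matrix belonging to
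the first relation in (\ref{wanted}) for $k=0$, or to the second for $k=1$. This is a Clifford+$T$ operation by \cite{giles}. The result is
\begin{equation}
\ket{\xi_{xk}}=e^{i\theta(1-2x-2k)}\lambda^{xk}\cdot\frac12\sum_j\lambda^{kj}\ket j\ket{u_j^0}\ket0 .
\end{equation}
Since $1-2x-2k+4xk=z$, this is (\ref{source}) with $\delta=0$.

To find the lists, we first find their tensors $Q$. Complex conjugation preserves $F$, as $\bar\lambda=\lambda^{-1}$. So we have $\Q$-linear maps
$\Lambda(a\otimes b)=\lambda a\otimes\lambda b$ and $\nu(a\otimes b)=a\bar b\in F$, which satisfy $Q(\lambda u)=\Lambda Q(u)$ and $\nu(Q(u))=\|u\|^2$.
In a rational basis of $F$, a symmetric tensor is a symmetric rational matrix. We look for positive definite ones with
\begin{equation}
\sum_jQ_j^1=\sum_jQ_j^0,\qquad \sum_j\Lambda^{j-1}Q_j^1=\sum_j\Lambda^jQ_j^0,\qquad \nu(Q_j^x)=\nu(Q_0^0) \label{linear}
\end{equation}
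for all $j,x$. These linear equations have rational coefficients, so their rational solutions are dense among the real ones. As positive definiteness
is an open condition, it is enough to find a real positive definite solution.

The algebra $F\otimes_\Q\R$ is a product of factors $F_\alpha$, each $\R$ or $\mathbb C$. Let $\lambda_\alpha$ be the components of $\lambda$, and put
$\rho_\alpha=|\lambda_\alpha|^2$. Let $I_\alpha\in F_\alpha\otimes_\R F_\alpha$ be $1\otimes1$ for a real factor and $1\otimes1+i\otimes i$ for a complex one.
Then $\Lambda I_\alpha=\rho_\alpha I_\alpha$. The automorphism $\lambda\mapsto\lambda^{-1}$ permutes the factors. If it maps $F_\alpha$ to itself, it preserves
the modulus there, and so $\rho_\alpha=1$. Elements of different factors have product zero, and hence $\nu(I_\alpha)=0$ whenever $\rho_\alpha\ne1$.
Now set
\begin{equation}
Q_j^x=\sum_\alpha\pi^x_\alpha(j)\,I_\alpha ,
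\end{equation}
where each $\pi_\alpha^x$ is a strictly positive probability distribution on $\{0,1,2,3\}$. If $\rho_\alpha=1$, take both distributions uniform. Otherwise choose them so that
\begin{equation}
\sum_j\pi_\alpha^0(j)\rho_\alpha^j=\rho_\alpha,\qquad \sum_j\pi_\alpha^1(j)\rho_\alpha^j=\rho_\alpha^2 .
\end{equation}
This is possible because $\rho_\alpha$ and $\rho_\alpha^2$ lie strictly between $1$ and $\rho_\alpha^3$. These tensors are positive definite and satisfy
(\ref{linear}). From now on $Q_j^x$ denotes a rational positive definite solution.

Let $b$ be a list forming a rational basis of $F$, and $\mathcal L$ the additive group it generates. Choose an integer $d\ge1$ with
$d\lambda^j\mathcal L\subset\mathcal L$ for $-1\le j\le3$. Subtract $\kappa Q(b)$ from $Q_0^0$ and from $Q_1^1$, with $\kappa>0$ rational and so small that they remain
positive definite. By completing squares, each of the eight resulting tensors is a positive rational combination of terms $a\otimes a$, and by rescaling we may take every $a$ in $d\mathcal L$.
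Restore the two terms $\kappa Q(b)$, multiply all coefficients by a common denominator $r$, and read them as multiplicities.
This gives lists with $Q(u_j^x)=rQ_j^x$. The lists $u_0^0$ and $u_1^1$ contain copies of $b$, and all remaining entries lie in $d\mathcal L$.

Each of the four concatenations in (\ref{wanted}) now lies in $\mathcal L$ and contains $b$. By (\ref{linear}), the two sides of each relation have the same $Q$,
and the eight norms are equal. By Lemma \ref{lists}, both relations hold once every list is repeated a suitable common number of times. \done

We can now prove the ``if'' half of Theorem \ref{exact}. Local unitaries are free, so let $U$ be algebraic. We use the transfer principle \cite{bpr}: polynomial
equations with real algebraic coefficients that have a real solution also have a real algebraic one.
Fix a circuit for $U$ made of CNOT gates, Hadamard gates and rotations. That the circuit equals $U$ is such a system in the sines and cosines
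of the angles and of the overall phase. So every $e^{i\theta}$ may be taken algebraic, and Lemmas \ref{compose} and \ref{algebraic} settle the case of two sites.

For three or more sites we use induction. Regard all sites but the last as one, and take an exact two-site network with local unitaries $X_1,X_2$.
We may assume that the outputs occupy the input positions and that every other qubit is measured. Fix the table of Pauli corrections. Exactness says that, for
each result, the corrected Kraus operator is a multiple of $U$. Together with unitarity, these are again polynomial equations with algebraic coefficients, so $X_1$ may be taken algebraic.
Now separate the merged sites, giving their ancillas and ebit halves to the first. By induction, $X_1$ has an exact network among them with Pauli corrections.
We omit those corrections and make all the measurements together. An omitted Pauli gate on a measured qubit at most flips its result, in a way that is known after the announcement.
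On an output qubit it joins the final correction. This is the required network. In particular, ${\rm diag}(1,1,1,\lambda)$ is exact for every
phase $\lambda$ not excluded in \cite{folkertsma}.

We turn to the converse statements, for which we allow a more general scheme. The sites share an arbitrary state $\ket\Psi$ of finitely many qubits. They apply a
product $X$ of single-site unitaries $X_i$, exchange qubits by a fixed permutation $S$, and apply a product $Y$ of single-site unitaries $Y_i$. A network takes this form when its measurements
are replaced by copying into message registers. Write $\Omega=YSX$ and fix the register sizes and $S$. Let $Z_\delta$ be the compact set of points
$v=(U,X_i,Y_i,\Psi,\eta)$, made of unitaries and unit vectors, for which
\begin{equation}
\big\|\,\Omega(\one\otimes\ket\Psi)-U\otimes\ket\eta\,\big\|_2\le\delta \label{near}
\end{equation}
in the Hilbert--Schmidt norm. The coordinates of $v$ are the real and imaginary parts of the entries. Put $M(v)=\bra\eta\Omega\ket\Psi$. This is a contraction on the
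$n$ data qubits, within $\delta$ of $U$.

Folkertsma {\it et al.} \cite{folkertsma} showed that deforming an exact scheme changes its gate only by local unitaries. We need this with an error term.
Since $\Omega$ is unitary, (\ref{near}) also says that $(\one\otimes\bra\eta)\Omega$ is within $\delta$ of $U\otimes\bra\Psi$. Along a differentiable path in $Z_\delta$ we have
$\dot\Omega=\dot YY^\dagger\Omega+\Omega X^\dagger\dot X$. Differentiating $M$ and using the two approximations gives
\begin{equation}
\dot M=KM+MK'+O(\delta\|\dot v\|_1),
\end{equation}
where
\begin{equation}
K=\langle\dot\eta|\eta\rangle+\bra\eta\dot YY^\dagger\ket\eta,\qquad
K'=\langle\Psi|\dot\Psi\rangle+\bra\Psi X^\dagger\dot X\ket\Psi .
\end{equation}
Both are sums of anti-Hermitian single-site operators, with operator norm at most $\|\dot v\|_1$, and the implied constant is absolute.
Let $f$ be a real polynomial in the real and imaginary parts of a matrix, invariant under local equivalence. Its derivative in the direction $KM+MK'$ vanishes, so
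\begin{equation}
\Big|\frac{d}{dt}f(M)\Big|\le C_f\,\delta\,\|\dot v\|_1,\qquad |f(M)-f(U)|\le C_f\,\delta, \label{rigid}
\end{equation}
where $C_f$ depends on $f$ but not on the sizes of the other registers.

For $\delta=0$, the set $Z_0$ is defined by polynomial equations over $\Q$. Each connected component of such a set contains a point with algebraic coordinates and is
connected by piecewise differentiable paths \cite[Chapter 5]{bpr}. By (\ref{rigid}), every invariant $f(U)$ is constant on the component. Invariant polynomials separate the orbits of a compact
group, so all gates in the component are locally equivalent to an algebraic one. This completes Theorem \ref{exact}. It also shows that other finite shared states and one round of quantum messages do not enlarge the class of exact gates.

Finally we prove the lower bound of Theorem \ref{approx}. Take a two-site network with $E$ ebits and error at most $\epsilon$, so that its entanglement fidelity with $U$ is at least $1-\epsilon$.
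We first bound its size. The action of $A$ before the announcement is given by Kraus operators $K_a$ on a space of dimension $d\le2^{n+E}$. By the polar decomposition we may take them to be positive
$d\times d$ matrices, moving the isometric parts into the correction. If $K_a$ is replaced by $\sqrt{t_a}K_a$, the fidelity is linear in the numbers $t_a\ge0$, and
$\sum_at_aK_a^2=\one$ imposes $d^2$ real linear equations. The maximum is attained at a vertex, where at most $d^2$ of the $t_a$ are nonzero. We then do the same for $B$.
The messages now have $O(n+E)$ bits, and the corrections can be made unitary with $O(n+E)$ ancillas. We obtain a scheme on $O(n+E)$ qubits whose layout depends only on $E$ and the input sizes.
For the best choice of $\eta$, the square of the norm in (\ref{near}) is at most $2^{n+1}(1-\sqrt{1-\epsilon})$. Hence $U$ occurs in a point of
\begin{equation}
Z_\delta\subset[-1,1]^D,\qquad \delta=\sqrt{2^{n+1}\epsilon},\qquad D=2^{O(n+E)} .
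\end{equation}

Let $f$ be the sum of the fourth powers of the operator Schmidt coefficients across the two sites. This is an invariant polynomial of degree four. It is not constant on gates, being proportional to
$\cos^4\theta+\sin^4\theta$ on $e^{i\theta\sigma_z\otimes\sigma_z}$. We estimate the set $I=\{f(M(v)):v\in Z_\delta\}$ in the spirit of Yomdin's quantitative Sard theorem \cite{yomdin}.

For $y\in I$, let $v(y)$ be the lexicographically least point of $Z_\delta$ with $f(M(v))=y$. The graph of each coordinate $v_l(y)$ is defined by a formula with two free variables,
two blocks $\exists v\,\forall v'$ of $D$ variables each, and $O(D)$ polynomials of bounded degree. By quantifier elimination \cite[Theorem 14.16]{bpr}, such a formula is equivalent to a
quantifier-free one in which the number and degrees of the polynomials are $D^{O(D^2)}$. A cylindrical decomposition of the plane, adapted to their irreducible factors and the first derivatives of
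these, has a number of pieces polynomial in those bounds \cite[Chapter 11]{bpr}. Over each of its open intervals in $I$, the graph is a single arc on which the implicit derivative has constant sign.
Doing this for every $l$, we divide $I$ into $J=D^{O(D^2)}$ points and open intervals, on each of which all the $v_l$ are differentiable and monotone.

On such an interval, differentiating $f(M(v(y)))=y$ and using (\ref{rigid}) gives
\begin{equation}
1\le C_f\,\delta\sum_{l=1}^D|v_l'(y)| .
\end{equation}
Each $v_l$ changes by at most 2, so the interval has length at most $2C_fD\delta$. By the second part of (\ref{rigid}), the values $f(U)$ of all gates with $E(U,\epsilon)\le E$ therefore lie in a set of measure at most
\begin{equation}
2C_f(D+1)J\delta\le2^{2^{bE}}\sqrt\epsilon .
\end{equation}
Here $b>0$ is an absolute constant and $E$ is large enough in terms of $n$.

Put $\epsilon_E=2^{-4\cdot2^{bE}}$. The corresponding measures have a finite sum over $E$. By the Borel--Cantelli lemma, there is a null set of real numbers such that, whenever $f(U)$ lies outside it,
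$E(U,\epsilon_E)>E$ for all large $E$. A nonconstant analytic function on a connected manifold has nonzero gradient almost everywhere, so the preimage of a null set is null. The conclusion thus holds for almost every $U$,
and for $e^{i\theta\sigma_z\otimes\sigma_z}$ with almost every $\theta$. For such a gate and $\epsilon_{E+1}<\epsilon\le\epsilon_E$ with $E$ large,
\begin{equation}
E(U,\epsilon)\ge E+1>\frac{\log\log(1/\epsilon)-2}{b},
\end{equation}
which completes Theorem \ref{approx}.

We have found that the measurements of a whole computation can be postponed with finitely many ebits and no error exactly when its unitary is algebraic up to local gates, and that
a typical gate between two sites costs $\Theta(\log\log(1/\epsilon))$ ebits. These results concern accuracy at a fixed number of qubits. Our constants are large, and our $C_n$ is doubly exponential in $n$,
so the scheme of \cite{beigi} remains better for many qubits at a fixed error. It would be useful to combine the two scalings. We also do not know whether the doubly logarithmic
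bound extends to three sites, nor can we name a particular gate that obeys the lower bound.

\begin{thebibliography}{99}

\bibitem{eisert} J. Eisert, K. Jacobs, P. Papadopoulos and M. B. Plenio, Phys. Rev. A {\bf 62}, 052317 (2000).

\bibitem{gottesman} D. Gottesman and I. L. Chuang, Nature {\bf 402}, 390 (1999).

\bibitem{song} D. Song, {\it Post-measurement nonlocal gates}, arXiv preprint (March 2003).

\bibitem{vaidman} L. Vaidman, Phys. Rev. Lett. {\bf 90}, 010402 (2003).

\bibitem{buhrman} H. Buhrman, N. Chandran, S. Fehr, R. Gelles, V. Goyal, R. Ostrovsky and C. Schaffner, SIAM J. Comput. {\bf 43}, 150 (2014).

\bibitem{beigi} S. Beigi and R. K\"onig, New J. Phys. {\bf 13}, 093036 (2011).

\bibitem{gonzales} A. Gonzales and E. Chitambar, {\it Bounds on instantaneous nonlocal quantum computation}, IEEE Trans. Inf. Theory {\bf 66}, 2951 (2020); arXiv:1810.00994.

\bibitem{yu} L. Yu, R. B. Griffiths and S. M. Cohen, Phys. Rev. A {\bf 85}, 012304 (2012).

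\bibitem{speelman} F. Speelman, {\it Instantaneous non-local computation of low T-depth quantum circuits}, TQC 2016, LIPIcs {\bf 61}, 9:1 (2016); arXiv:1511.02839.

\bibitem{folkertsma} M. Folkertsma, D. Grinko, G. Muuss and F. Speelman, {\it Perfect non-local quantum computation is impossible}, arXiv:2609.40228 (2026).

\bibitem{giles} B. Giles and P. Selinger, Phys. Rev. A {\bf 87}, 032332 (2013).

\bibitem{cirac} J. I. Cirac, W. D\"ur, B. Kraus and M. Lewenstein, Phys. Rev. Lett. {\bf 86}, 544 (2001).

\bibitem{groisman} B. Groisman and B. Reznik, Phys. Rev. A {\bf 66}, 022110 (2002).

\bibitem{barenco} A. Barenco {\it et al.}, Phys. Rev. A {\bf 52}, 3457 (1995).

\bibitem{kraus} B. Kraus and J. I. Cirac, Phys. Rev. A {\bf 63}, 062309 (2001).

\bibitem{amy} M. Amy, M. Crawford, A. N. Glaudell, M. L. Macasieb, S. S. Mendelson and N. J. Ross, {\it Catalytic embeddings of quantum circuits}, arXiv:2305.07720 (2023).

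\bibitem{bpr} S. Basu, R. Pollack and M.-F. Roy, {\it Algorithms in Real Algebraic Geometry}, 2nd ed. (Springer, 2006).

\bibitem{yomdin} Y. Yomdin, Math. Ann. {\bf 264}, 495 (1983).

\end{thebibliography}

\end{document}
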